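\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Hb}{\overline{\mathbb H}}
\newcommand{\Cg}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\title{On the delocalization and multifractality of the eigenvectors of sparse hermitian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the eigenvectors of the giant component of the Erd\H os--R\'enyi graph $G(n,\frac pn)$ with real or complex Gaussian weights and fixed mean degree $p>1$. Let $E\ne0$ be any energy in the delocalized phase of the limiting tree. We prove that, with high probability, all eigenvectors with eigenvalues near $E$ are delocalized, and we find the exact power of $n$ in each of their $\ell^r$ norms, $2\le r\le\infty$. The answer depends on one number $\kappa\in(0,1/2)$, defined by an explicit product of random $2\times2$ matrices. The $\ell^r$ norm has the same exponent as for GUE if $r\le2+2\kappa$, and it equals $n^{-\kappa/(2+2\kappa)+o(1)}$ for all larger $r$. Thus the delocalized phase is multifractal for every finite $p$. As $p\to\infty$, the exponent of the sup norm tends to $1/6$ and not to the GUE value $1/2$.
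\end{abstract}

\section{Introduction and main results}

Let
\begin{equation}\label{ens}
M_n=(d_{jk}w_{jk})_{j,k=1}^n
\end{equation}
be a hermitian matrix in which all variables $d_{jk},w_{jk}$, $j\le k$, are independent. Here $d_{jk}$ equals $p^{-1/2}$ with probability $p/n$ and is zero otherwise, and $w_{jk}$ is a standard Gaussian variable. The off-diagonal $w_{jk}$ are either all complex ($\beta=2$) or all real ($\beta=1$). The number $p>1$ does not depend on $n$. The nonzero entries form an Erd\H os--R\'enyi graph with one giant component. The other components have $O(\log n)$ vertices, so only the eigenvectors of the giant one can be delocalized.

The limiting eigenvalue distribution of such matrices was computed in \cite{RB} and established in \cite{KSV,BL}. Mirlin and Fyodorov \cite{MF,FM} argued by supersymmetry that the ensemble has an Anderson transition and that its delocalized phase follows Wigner--Dyson statistics; see also \cite{EE}. Our starting point is the paper of Afanasiev \cite{Af}. He proved for $\beta=2$ and $p>2$ that the second correlation function of the characteristic polynomials has the GUE form in an interval of energies. These works raise the question of how closely a matrix with finite $p$ resembles a Gaussian one in its delocalized phase. We answer it for the size of the eigenvectors.

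A unit eigenvector of GUE satisfies $\|\psi\|_r=n^{1/r-1/2+o(1)}$ for all $r\ge2$. The same complete delocalization holds for unweighted Erd\H os--R\'enyi graphs if $p\ge C\log n$ \cite{HKM}, and, away from zero and the edges, if $p\gg\sqrt{\log n}$ \cite{ADK}. For bounded degrees it is known for random regular graphs \cite{HY}. For these graphs bulk universality has recently been proved as well \cite{HHW,O1}, also under weak diagonal disorder \cite{O2}. For Erd\H os--R\'enyi graphs with large fixed $p$, the limiting unweighted tree has absolutely continuous spectrum \cite{AB}. Mobility edges of the Anderson model on regular trees and graphs are studied in \cite{AW,AL,LL}.

The closest work to ours is non-rigorous. Cugliandolo, Schehr, Tarzia and Venturelli \cite{CSTV} solved the cavity equation of the weighted graph numerically. They found a power tail of the local density of states and predicted a delocalized but multifractal phase for small $p>1$. Further cavity computations are in \cite{BR}. We prove that this phase exists, that it fills the whole delocalized region (apart from $E=0$, which we do not treat) for every finite $p$, and we identify its exponents.

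We need two definitions. Let $W$ have the law of $|w_{12}|^2/p$, that is, the Gamma law with shape $\beta/2$ and mean $1/p$. Let $\mathbb T_c$ be the Galton--Watson tree with Poisson$(c)$ offspring and independent edge weights distributed as $\sqrt W$. Let $\mathbb H$ be the upper half-plane. For $z\in\Hb$ with $\Re z\neq0$ and a probability measure $\mu$ on $\Hb$, let $T_z\mu$ be the law of
\begin{equation}\label{cav}
-\frac1D,\qquad D=z+\sum_{j=1}^{\nu}W_jg_j,
\end{equation}
where $\nu\sim{\rm Poisson}(p)$, $W_j\sim W$ and $g_j\sim\mu$ are independent. For $\Im z>0$ the cavity equation $\mu=T_z\mu$ \cite{AAT} has a unique solution $\mu_z$. It is the limiting law of $G_{11}(z)$, where $G(z)=(M_n-z)^{-1}$ (see \cite{BL} and Section \ref{s:law}). We call an energy $E\ne0$ \emph{delocalized} if
\begin{equation}\label{deloc}
\limsup_{\eta\downarrow0}\int\min(1,\Im g)\,d\mu_{E+i\eta}(g)>0 .
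\end{equation}
This is the usual criterion for absolutely continuous spectrum of $\mathbb T_p$.

Next, let $p_*<1$ solve $p_*e^{-p_*}=pe^{-p}$. The tree $\mathbb T_{p_*}$ is almost surely finite. Let $-1/X$ be its Green function at the root at the real energy $E\neq0$, and let $w=\sqrt W$ be independent of $X$. Let $A_1,A_2,\ldots$ be independent copies of the matrix $A$ below, and put
\begin{equation}\label{Lam}
A=\begin{pmatrix}X/w&-w\\1/w&0\end{pmatrix},\quad \Pi_\ell=A_\ell\cdots A_1,\quad
\Lambda(s)=p_*\lim_{\ell\to\infty}\big(\Ex\|\Pi_\ell\|^{2s}\big)^{1/\ell}.
\end{equation}
By Lemma \ref{l:kappa}, the equation $\Lambda(\kappa)=1$ has exactly one solution $\kappa=\kappa(p,E)$ in $(0,1/2)$. It is an exponent of Kesten's type \cite{Ke}.

\begin{theorem}\label{t:main}
Let $p>1$ and let $E$ be delocalized. Fix $\delta>0$ and $0<a<1/(2+2\kappa)$. For every sufficiently small $\eps>0$ the following holds with probability tending to one. The giant component has at least $n^{\eps/2}$ eigenvalues in
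$$I_n=[E-n^{-1+\eps},E+n^{-1+\eps}],$$
and every unit eigenvector $\psi$ of the giant component with eigenvalue in $I_n$ satisfies
\begin{enumerate}[(i)]
\item for all $r\in[2,\infty]$
$$n^{-\alpha(r)-\delta}\le\|\psi\|_r\le n^{-\alpha(r)+\delta},\qquad \alpha(r)=\min\Big\{\frac12-\frac1r,\ \frac{\kappa}{2+2\kappa}\Big\};$$
\item
$$n^{1-2a(1+\kappa)-\delta}\le\#\{j:|\psi(j)|\ge n^{a-1/2}\}\le n^{1-2a(1+\kappa)+\delta}.$$
\end{enumerate}
\end{theorem}

\emph{Remarks}
\begin{enumerate}
\item Define the fractal dimensions by $\sum_j|\psi(j)|^{2q}=n^{-(q-1)D_q+o(1)}$. Then $D_q=1$ for $1<q\le1+\kappa$, and $D_q=q\kappa/((q-1)(1+\kappa))<1$ for larger $q$. Since $\kappa<1/2$, we always have $D_2<2/3$.
\item The energy is fixed, and no assumption besides \eqref{deloc} is made. In particular, $p$ need not be large and $E$ may be close to a mobility edge. The bounds hold for each eigenvector in the window, for instance for the one whose eigenvalue is nearest to $E$.
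\item The proof uses the continuous distribution of the weights and does not cover unweighted graphs. We make no claim about the limiting eigenvalue process.
\end{enumerate}

The upper bounds come from the following estimate near the scale of the eigenvalue spacing. Put $K=\log^2n$, and let $\Cg$ be the union of the components with more than $K$ vertices. With high probability $\Cg$ is the giant component.

\begin{theorem}\label{t:mom}
Let $p>1$, let $E$ be delocalized, and let $0<s<\kappa$ and $0<\eps<1$. Then
$$\sup_n\ \Ex\,\frac1n\sum_{j\in\Cg}\big(\Im G_{jj}(E+in^{-1+\eps})\big)^{1+s}<\infty .$$
\end{theorem}

Our last result shows that \eqref{deloc} does hold for large $p$, and describes $\kappa$ in that limit.

\begin{theorem}\label{t:large}
Let $I\subset(-2,2)$ be compact. If $p\ge p_0(I)$, then every $E\in I\setminus\{0\}$ is delocalized. For each $E\ne0$ we have $\kappa(p,E)\to1/2$ as $p\to\infty$.
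\end{theorem}

\emph{Remarks}
\begin{enumerate}
\item So the exponent of $\|\psi\|_\infty$ is smaller than $1/6$ for every finite $p$ and tends to $1/6$ as $p\to\infty$.
\item The value $1/6$ has a simple heuristic explanation. Suppose two paths with two edges each hang from one vertex, and their outer weights are within $\Gamma$ and $\sqrt\Gamma$ of $|E|$. They carry a resonance of width $\Gamma$ near $E$, on which an eigenvector has size $(n\Gamma)^{-1/2}$. This occurs at a fraction $\Gamma^{3/2}$ of the vertices, so the narrowest such resonance has $\Gamma=n^{-2/3}$. Longer pendant trees lower $\kappa$ from $1/2$ to the root of $\Lambda$.
\end{enumerate}

In Section \ref{s:law} we show that the cavity equation has at most one non-real solution on the real axis, and we deduce a local law down to the scale $n^{-1+\eps}$. Theorems \ref{t:mom}, \ref{t:main} and \ref{t:large} are proved in Sections \ref{s:mom}, \ref{s:main} and \ref{s:large}. The Appendix contains auxiliary facts.

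We borrow several ideas: fractional moments from \cite{AM}, the continuity argument for local laws from \cite{ESY}, the hyperbolic metric in tree recursions from \cite{FHS}, and conservation of current on trees from \cite{MD,AS}. Pendant trees are a classical source of localized states in unweighted graphs \cite{CC}.

Positive constants $c,C$ may change from line to line. They may depend on $p$, $E$ and fixed exponents, but not on $n$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-q})$ for every $q$.

\section{Cavity equation and local law}\label{s:law}

We will delete vertices repeatedly. So let $M=M_N$ be a principal $N\times N$ submatrix of \eqref{ens}, where $N=n-O(\sqrt n)$. All estimates are uniform in $N$. We write $z=E+i\eta$ and $G=(M-z)^{-1}$. The superscript $(S)$ indicates that the vertices of $S$ have been deleted. If $\mathbf w$ is the first column of $M$ without its first entry, then
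\begin{equation}\label{schur}
G_{11}=-1/D_1,\qquad D_1=z-M_{11}+\langle\mathbf w,G^{(1)}\mathbf w\rangle .
\end{equation}
The identities $\Im G=\eta G^*G$ and $G_{jj}-G^{(1)}_{jj}=G_{j1}G_{1j}/G_{11}$ give
\begin{equation}\label{ward}
\sum_l|G_{jl}|^2=\sum_l|G_{lj}|^2=\frac{\Im G_{jj}}\eta,\qquad \sum_{j\ne1}|G_{jj}-G^{(1)}_{jj}|\le\frac1\eta .
\end{equation}

\begin{proposition}\label{p:law}
Let $E$ be delocalized and let $\eps,\delta,\sigma\in(0,1)$. There are $t,\eta_0\in(0,1)$, and a constant $C_\sigma$ independent of $\delta$, such that for $n^{-1+\eps}\le\eta\le\eta_0$ we have w.o.p.
\begin{equation}\label{law}
\frac1N\sum_j|G_{jj}|^\sigma\le C_\sigma,\qquad \#\{j\in\Cg:\Im G_{jj}<t\}\le\delta N .
\end{equation}
\end{proposition}

\subsection{Averaging over the weights}

\begin{lemma}\label{l:av}
Let $R$ have a Gamma law with shape $\alpha$, and let $\zeta\in\mathbb H$, $Y\in\Hb$, $0<\sigma<1$. Then
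$$\Ex\,\Im\frac{-1}{\zeta+RY}\le C2^{\alpha/2}\,\Ex\frac1{|\zeta|+R|Y|},\qquad
\Ex|\zeta+RY|^{-\sigma}\le C_\sigma2^{\alpha/2}|\zeta|^{-\sigma}.$$
\end{lemma}

\emph{Proof.} For $0<\sigma\le1$ the function $F(r)=(-i(\zeta+rY))^{-\sigma}$ is analytic and bounded as long as $rY\in\Hb$. In $\Ex F(R)$ rotate the half-line of integration by $\pi/4$ if $\arg Y\le\pi/2$, and by $-\pi/4$ otherwise. On the new half-line $\arg(rY)\in[\pi/4,3\pi/4]$, so $|\zeta+rY|\ge c(|\zeta|+|rY|)$. The modulus of the density there is $2^{\alpha/2}$ times the density of $\sqrt2R$. Hence
$$|\Ex F(R)|\le C2^{\alpha/2}\Ex(|\zeta|+R|Y|)^{-\sigma}.$$
Finally, $\Re F(R)=\Im(-1/(\zeta+RY))$ if $\sigma=1$, and $\Re F\ge\cos(\pi\sigma/2)|F|$. $\blacksquare$

\medskip
Suppose that vertex $1$ has $k\geq1$ given neighbors and no loop. Then $D_1=z+RY$, where $R=\|\mathbf w\|^2$ is Gamma with shape $\beta k/2$ and is independent of $Y\in\Hb$. If there is a loop, we average over the bounded density of $M_{11}$ instead. The degree has exponential moments, so for all $\eta>0$
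\begin{equation}\label{apr}
\Ex\big[|G_{11}|^\sigma+\Im G_{11}\,\big|\,M^{(1)}\big]\le C_\sigma .
\end{equation}
The choice $R=\sum W_j$ in \eqref{cav}, with Fatou's lemma if $\eta=0$, gives in the same way
\begin{equation}\label{apr2}
\int|g|^\sigma\,dT_z\mu(g)\le C_\sigma\qquad\text{for all }\mu\text{ and }\eta\ge0 .
\end{equation}
In particular $D\neq0$ almost surely. Let $-1/X(z)$ be the root Green function of $\mathbb T_{p_*}$. It satisfies \eqref{cav} with $\nu\sim{\rm Poisson}(p_*)$. Therefore
\begin{equation}\label{apr3}
\Ex|X(z)|^{-\sigma}+\Ex|X(z)|^{\sigma}\le C_\sigma,\qquad0\le\eta\le1,
\end{equation}
and this constant does not depend on $p$.

\subsection{Uniqueness}

A measure on $\Hb$ is called non-real if it charges $\mathbb H$.

\begin{lemma}\label{l:uniq}
For $E\ne0$ and $\eta\ge0$ the equation $\mu=T_z\mu$ has at most one non-real solution.
\end{lemma}

\emph{Proof.} Let $\mu,\mu'$ be two such solutions. Apply \eqref{cav} to pairs $(g_j,g_j')$, using the same $\nu$ and $W_j$ in both coordinates. This is a continuous map of the compact convex set of couplings of $\mu$ and $\mu'$ to itself. By the Schauder--Tychonoff theorem it has a fixed point.

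Let $(g,g')$ and $(\tilde g,\tilde g')$ be independent pairs with this fixed law. Write $g=-1/D$, and similarly for the other three variables. We have $\Pb(\Im g\,\Im g'>0)>0$, because with positive probability $\nu=2$, $\Im g_1>0$ and $\Im g_2'>0$. Put
$$\mathcal J=p\,\Ex\frac{W|g-g'|\sqrt{\Im\tilde g\,\Im\tilde g'}}{|1-Wg\tilde g|\,|1-Wg'\tilde g'|}.$$
This can be rewritten in two ways:
\begin{equation}\label{two}
\mathcal J=p\,\Ex\frac{W|g-g'|\sqrt{\Im\tilde D\,\Im\tilde D'}}{|\tilde D+Wg|\,|\tilde D'+Wg'|}
=p\,\Ex\frac{|D-D'|\,W\sqrt{\Im\tilde g\,\Im\tilde g'}}{|D+W\tilde g|\,|D'+W\tilde g'|}.
\end{equation}
Lemma \ref{l:av}, applied to the size-biased law of $W$, gives
$$\Ex_W\frac{W\Im\zeta}{|\zeta+Wg|^2}\le\frac C{\max(|\zeta|,|g|)}.$$
By the first form of $\mathcal J$, the Cauchy--Schwarz inequality and \eqref{apr2},
$$\mathcal J\le C\,\Ex\big(|g\tilde g'|^{1/2}+|g'\tilde g|^{1/2}\big)<\infty .$$

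In \eqref{cav} put $\Delta_j=W_j(g_j-g_j')$, $y_j=W_j\Im g_j$ and $y_j'=W_j\Im g'_j$. The terms of the sum form a Poisson process. By the Mecke formula, multiplying by $p$ and adding one independent term is the same as summing over the existing terms. Apply this to the second form in \eqref{two}, and at the end to the first form:
\begin{align*}
\mathcal J&=\Ex\frac1{|DD'|}\sum_j\sqrt{y_jy_j'}\,\Big|\sum_{l\ne j}\Delta_l\Big|
\le\Ex\frac1{|DD'|}\sum_l|\Delta_l|\sum_{j\ne l}\sqrt{y_jy_j'}\\
&\le\Ex\frac1{|DD'|}\sum_l|\Delta_l|\Big(\eta+\sum_{j\ne l}y_j\Big)^{1/2}\Big(\eta+\sum_{j\ne l}y'_j\Big)^{1/2}=\mathcal J .
\end{align*}
So both inequalities are equalities. Considering the event $\{\nu=3,\ y_1y_1'>0\}$, we see that $|\Delta_2+\Delta_3|=|\Delta_2|+|\Delta_3|$ almost surely. Hence $g-g'$ lies on a deterministic closed ray from the origin, and so does $D-D'=\sum\Delta_j$.

Now $g-g'=(D-D')/(DD')$. Thus $D\ne D'$ implies $DD'>0$, which forces $D$ to be real. If $\Pb(g\ne g')>0$, then with positive probability $\nu=2$, $y_1>0$ and $\Delta_2\neq0$. On this event $D\ne D'$ and $\Im D>0$, a contradiction. $\blacksquare$

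\subsection{Proof of Proposition \ref{p:law}}

Let $n^{-1+\eps}\le\eta\le1$. We apply Lemma \ref{l:conc} of the Appendix to $F_j=|G_{jj}|^\sigma-C_\sigma$. By \eqref{ward} and H\"older's inequality, deleting vertex $1$ changes the average of the $F_j$ by $O((N\eta)^{-\sigma})$. The other hypotheses follow from \eqref{apr}. This proves the first bound in \eqref{law}, after increasing $C_\sigma$ by one.

\emph{An approximate equation.} Let $\hat\mu=\hat\mu(z)$ be the empirical law of the $G_{jj}$. We use the metric $\rho(\mu,\mu')=\inf\Ex\min(1,|g-g'|)$, where the infimum is over couplings. It metrizes weak convergence.

Fix a real $h\in C^1_c(\mathbb C)$. The function $h(-1/D)$ is bounded and Lipschitz in $D$. Hence $\int h\,dT_z\mu$ is Lipschitz in $z$ and $\mu$. By \eqref{ward}, $\rho(\hat\mu,\hat\mu^{(1)})\le C/(N\eta)$.

Condition on $M^{(1)}$. Dropping the off-diagonal terms of the quadratic form in \eqref{schur} changes the mean of $h(G_{11})$ by at most
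$$\frac C{N^2}\sum_{j,l}|G^{(1)}_{jl}|^{1/2}\le\frac CN\sum_j\Big(\frac{\Im G^{(1)}_{jj}}{N\eta}\Big)^{1/4}\le C(N\eta)^{-1/4},$$
where the last bound holds w.o.p. Up to $O(n^{-1/2})$ in total variation, there is no loop and the neighbors of $1$ are a Poisson$(p)$ number of independent uniform vertices. Therefore w.o.p.
$$\Ex[h(G_{11})\,|\,M^{(1)}]=\int h\,dT_z\hat\mu^{(1)}+O(n^{-\eps/4}).$$
Lemma \ref{l:conc}, with $F_j=\pm(h(G_{jj})-\int h\,dT_z\hat\mu)$, now shows that w.o.p.
\begin{equation}\label{approx}
\Big|\int h\,d(\hat\mu-T_z\hat\mu)\Big|\le n^{-c}.
\end{equation}
Also, w.o.p.\ $\hat\mu$ lies in the compact set $\mathcal K=\{\mu:\int|g|^{1/2}d\mu\le C_{1/2}\}$. For fixed $\eta>0$, compactness, \eqref{approx} and Lemma \ref{l:uniq} show that $\mu_z$ exists, and that w.o.p.\ $\hat\mu(z)$ lies in any given neighborhood of it.

\emph{Continuity argument.} By \eqref{deloc} and \eqref{apr2}, the measures $\mu_{E+i\eta}$ converge along some sequence $\eta\downarrow0$ to a non-real solution $\mu_E$ of $\mu=T_E\mu$. Let $\mathcal R$ be the set of measures carried by $\mathbb R$, and let $0<3\delta'<\rho(\mu_E,\mathcal R)$.

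By Lemma \ref{l:uniq}, every solution at $z=E$ belongs to $\{\mu_E\}\cup\mathcal R$. By compactness there are finitely many test functions and $\eta_1>0$ with the following property for large $n$. If $\eta\le\eta_1$, $\hat\mu\in\mathcal K$, and \eqref{approx} holds for these functions, then $\hat\mu$ is within $\delta'$ of $\{\mu_E\}\cup\mathcal R$.

Choose $\eta_0\le\eta_1$ with $\rho(\mu_{E+i\eta_0},\mu_E)<\delta'/2$. Then w.o.p.\ $\hat\mu(E+i\eta_0)$ is within $\delta'$ of $\mu_E$. Decrease $\eta$ from $\eta_0$ in steps of length at most $n^{-3}$, taking a union bound over the steps. Each step moves $\hat\mu$ by at most $1/n$, so $\hat\mu$ cannot pass to the $\delta'$-neighborhood of $\mathcal R$. Thus w.o.p.
\begin{equation}\label{close}
\rho(\hat\mu(E+i\eta),\mu_E)\le\delta',\qquad n^{-1+\eps}\le\eta\le\eta_0 .
\end{equation}

\emph{Small components.} By \eqref{cav}, $u=\mu_E(\mathbb R)$ satisfies $u=e^{-p(1-u)}$. Since $u<1$, we have $u=p_*/p$, the extinction probability of $\mathbb T_p$. Choosing first $t$ and then $\delta'$ small, we get from \eqref{close}
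$$\#\{j:\Im G_{jj}<t\}\le(p_*/p+\delta/2)N .$$

Let $U$ count the vertices whose component has at most $q$ vertices and no eigenvalue within $1/q$ of $E$. A finite tree almost surely does not have the eigenvalue $E\ne0$, as one sees by scaling its weights. So $\Ex U\ge(p_*/p-\delta/4)N$ for a large fixed $q$ and large $n$.

One entry of $M$ changes $U$ by at most $2q$, and it is nonzero with probability $p/n$. The martingale that exposes the entries therefore has bounded increments and total conditional variance $O(n)$. Freedman's inequality \cite{Fr} gives $U\ge(p_*/p-\delta/2)N$ with probability $1-O(e^{-cn})$. The vertices counted by $U$ are outside $\Cg$ and have $\Im G_{jj}\le q^2\eta$. We may take $\eta_0<t/q^2$, and subtraction gives the second bound in \eqref{law}. $\blacksquare$

\section{Proof of Theorem \ref{t:mom}}\label{s:mom}

We prove the theorem for every $M_N$ with $N=n-O(\sqrt n)$. Let $\eta=n^{-1+\eps}$ and $0<s<\kappa$. Let $d$ be the hyperbolic distance in $\mathbb H$, and put $Q(\zeta)=e^{d(\zeta,i)}$. Then
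$$Q(\zeta)+Q(\zeta)^{-1}=\frac{1+|\zeta|^2}{\Im\zeta},\qquad Q(-1/\zeta)=Q(\zeta).$$
Also $Q(\gamma(i))=\|B\|^2$ if $\gamma$ is the M\"obius map of a matrix $B\in SL_2(\mathbb R)$. By the Schwarz--Pick lemma, every holomorphic $\gamma:\mathbb H\to\mathbb H$ satisfies
\begin{equation}\label{pick}
Q(\gamma(\zeta))\le Q(\gamma(i))\,Q(\zeta).
\end{equation}
Put $f=\min(Q,n)^s$ and
$$Z_N=\Ex[f(D_1);\,1\in\Cg],\qquad Z'_N=\Ex[f(D_1);\,1\text{ has at least two neighbors in }\Cg^{(1)}].$$
Since $f\le n^{1/2}$, events of probability $n^{-1+o(1)}$ contribute $o(1)$ to these expectations.

\begin{lemma}\label{l:branch}
For every $\delta>0$ and all large $n$ we have $Z_N'\le\delta Z_{N-1}+C_\delta$.
\end{lemma}

\emph{Proof.} Fix $\sigma\in(2s,1)$. We may assume that $M_{11}=0$ and that $M^{(1)}$ satisfies \eqref{law} with a small $\delta_1$ in place of $\delta$. Fix $M^{(1)}$, and in this proof write $G$ for its resolvent. Let $j_1,\ldots,j_k$ be the neighbors of $1$, and put
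$$y_l=\Im G_{j_lj_l},\qquad V=1+\sum_{l,m}|G_{j_lj_m}| .$$

We have $|D_1|\le C(1+\|\mathbf w\|^2)V$. Moreover, for each $l$,
$$\Im D_1\ge\eta\|G\mathbf w\|^2\ge y_l\,|\mathbf w(j_l)-c_l|^2,$$
where $c_l\in\mathbb C$ depends only on the other entries of $\mathbf w$. Since $2s<1$, the average of $f(D_1)$ over the weights is at most $Ck\Phi$, where
$$\Phi=\min\Big(n,\frac{V^2}{\max(y_1,y_2)}\Big)^s .$$
A given $k$-set is the set of neighbors with probability at most $(p/n)^k$. So it suffices to bound
\begin{equation}\label{ksum}
\sum_{k\ge2}\frac{p^k}{k!}k^3\,\Ex'[\Phi;\ j_1,j_2\in\Cg^{(1)}],
\end{equation}
where $\Ex'$ averages over independent uniform $j_1,\ldots,j_k$.

By \eqref{ward}, the averages of $|G_{jl}|^\sigma$ and $|G_{lj}|^\sigma$ over $l$ are at most $(\Im G_{jj})^{\sigma/2}$. With \eqref{law} this gives $\Ex'V^\sigma\le Ck^2$. Hence the event $\max(y_1,y_2)\ge t$ contributes at most $Ck^2t^{-s}$ to the average in \eqref{ksum}.

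Now let $y_1,y_2<t$. Let $V'$ be $V$ without the term $l=m=1$. Then $V\le(1+|G_{j_1j_1}|)V'$, and so $\Phi\le Cf(G_{j_1j_1})V'^{2s}$. For fixed $j_1$ with $y_1<1$ we again have $\Ex'V'^\sigma\le Ck^2$. By H\"older's inequality and \eqref{law},
$$\Ex'[V'^{2s};\ j_2\in\Cg^{(1)},\,y_2<t\mid j_1]\le Ck^2\delta_1^{1-2s/\sigma},$$
with $C$ independent of $\delta_1$. Averaging over $j_1$ and $M^{(1)}$, we obtain $Z_N'\le Ct^{-s}+C\delta_1^{1-2s/\sigma}Z_{N-1}$. $\blacksquare$

\begin{lemma}\label{l:Z}
For every $s<\kappa$ the quantities $Z_N$ are bounded.
\end{lemma}

\emph{Proof.} Since $\Lambda(s)<1$, we can fix $\ell$ with $p_*^\ell\Ex\|\Pi_\ell\|^{2s}<1/4$. By Section \ref{s:pend} and a union bound, w.o.p.\ all degrees are at most $K$, and after the deletion of any $\ell$ or fewer vertices the set $\Cg$ is a single component of size at least $cn$.

Let $1\in\Cg$ and put $v_1=1$. Given $v_1,\ldots,v_j$, the vertex $v_j$ has a neighbor in $\Cg^{(v_1,\ldots,v_j)}$. If it has exactly one, call it $v_{j+1}$. Otherwise stop. Stop also on reaching $v_{\ell+1}$. Let $u=v_{j+1}$, $0\le j\le\ell$, be the last vertex found.

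Let $S$ consist of $v_1,\ldots,v_j$ and of the small components of $M^{(v_1,\ldots,v_j)}$ adjacent to them. If $j\geq1$, then $S$ is connected, $|S|\le K^3$, and $v_ju$ is the only edge leaving $S$. By (P3) of Section \ref{s:pend}, we may assume that $S$ has no cycle or loop. It is then a path $v_1,\ldots,v_j$ with a finite tree, called a \emph{bush}, rooted at each $v_l$. The Schur formula gives
$$D_1=\gamma_1\circ\cdots\circ\gamma_j\big(-1/G^{(S)}_{uu}\big),\qquad\gamma_l(\zeta)=X_l(z)-W_l/\zeta .$$
Here $-1/X_l(z)$ is the root Green function of the bush at $v_l$, and $W_l=|M_{v_lv_{l+1}}|^2$. Furthermore $u\in\Cg^{(S)}$, and if $j<\ell$ then $u$ has at least two neighbors in $\Cg^{(S\cup\{u\})}$.

We sum over all possible $S$, using (P2) and \eqref{pick}:
\begin{equation}\label{rec}
Z_N\le o(1)+(1+o(1))\Big(\sum_{j<\ell}b_j\max_{N-K^3\le N'\le N}Z'_{N'}+b_\ell\max_{N-K^3\le N'<N}Z_{N'}\Big).
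\end{equation}
Here $b_j=p_*^j\,\Ex\,Q(\gamma_1\circ\cdots\circ\gamma_j(i))^s$, computed with independent bushes distributed as $\mathbb T_{p_*}$.

As $\eta\to0$, the map $\gamma_l$ converges almost surely to the M\"obius map of a copy of $A$. By \eqref{pick},
$$Q(\gamma_1\circ\cdots\circ\gamma_j(i))\le\prod_l\frac{1+|X_l(z)+iW_l|^2}{W_l}.$$
By \eqref{apr3} the right side has bounded moments of every order below $1/2$. Hence $b_j\to p_*^j\Ex\|\Pi_j\|^{2s}$. Lemma \ref{l:branch} with a small $\delta$ turns \eqref{rec} into
$$Z_N\le C+\tfrac12\max_{N-K^3-1\le N'<N}Z_{N'} .$$
Iterate this $\lceil K\rceil$ times and use $Z_{N'}\le n^{1/2}$ at the end. $\blacksquare$

\medskip
It remains to estimate $\Ex[(\Im G_{11})^{1+s};1\in\Cg]$. The event $M_{11}\ne0$ contributes $O(\eta^{-s}/n)$, as we see by averaging over $M_{11}$. Otherwise write $D_1=z+RY$ as in Section \ref{s:law}, and let $k$ be the degree of vertex $1$. Put $\omega=\eta+\Im Y/|Y|$.

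If $|D_1|\ge|E|/2$, then $\Im G_{11}\le C$. If not, then $R|Y|\ge|E|/2$, so $\Im D_1\ge c\omega$. In both cases $(\Im G_{11})^{1+s}\le C+C\omega^{-s}\Im G_{11}$. Lemma \ref{l:av} gives
$$\Ex_R(\Im G_{11})^{1+s}\le C+C2^{k}\omega^{-s}.$$
For every value of $R$ we have $\Im D_1\le(1+R|Y|)\omega\le C(1+|D_1|^2)\omega$. Also $\omega\ge1/n$. Thus $\omega^{-s}\le Cf(D_1)$, and
$$\Ex[(\Im G_{11})^{1+s};1\in\Cg]\le C+C\,\Ex[2^kf(D_1);1\in\Cg].$$
The right side is bounded, by H\"older's inequality and Lemma \ref{l:Z} for an exponent in $(s,\kappa)$. $\blacksquare$

\section{Proof of Theorem \ref{t:main}}\label{s:main}

In this section $M=M_n$, $\eta=n^{-1+\eps}$ and $z=E+i\eta$.

\subsection{Number of eigenvalues and upper bounds}

Put $\eta'=\eta/\log n$. By Proposition \ref{p:law}, w.o.p.
$$\sum_{j\in\Cg}\Im G_{jj}(E+i\eta')\ge cn .$$
The eigenvalues outside $I_n$ contribute at most $2(\eta'/\eta)\Im\operatorname{tr}G(z)$ to this sum. By \eqref{apr} this has mean $O(n/\log n)$. Each eigenvalue in $I_n$ contributes at most $1/\eta'$. So with high probability the giant component has at least $cn\eta'\ge n^{\eps/2}$ eigenvalues in $I_n$.

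A unit eigenvector with eigenvalue in $I_n$ satisfies $|\psi(j)|^2\le2\eta\Im G_{jj}(z)$. Fix $s<\kappa$. By Theorem \ref{t:mom} and Markov's inequality, with high probability all such eigenvectors of the giant component satisfy
$$\sum_j|\psi(j)|^{2+2s}\le n^{-s+2\eps}.$$
Take $s$ close to $\kappa$ and $\eps$ small. The upper bound in (ii) follows from Chebyshev's inequality. The upper bound in (i) follows by interpolation with $\|\psi\|_2=1$ if $r\le2+2s$, and by monotonicity of the norms if $r\geq2+2s$.

Since $\|\psi\|_r\ge\max(n^{1/r-1/2},\|\psi\|_\infty)$, the lower bound in (i) follows from that in (ii), with $a$ close to $1/(2+2\kappa)$. The rest of the section proves the lower bound in (ii).

\subsection{Traps}

A vertex set $S$ is a \emph{pendant tree with exit} $(v,u)$ if it spans a tree without loops, $v\in S$, and $vu$ is the only edge leaving $S$. Fix $0<a<1/(2+2\kappa)$. We call a pendant tree a \emph{trap} if $|S|\le K$ and the following holds. Whenever $\lambda\in I_n$ and $M\psi=\lambda\psi$ at all vertices of $S$, we have
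\begin{equation}\label{trap}
|\psi(u)|\le n^{-a}\max_S|\psi|,\qquad |M_{uv}\psi(v)|\le n^{-a}\max_S|\psi| .
\end{equation}
This property depends only on the rooted tree $(S,v)$ and the moduli of the weights, because on a tree the phases can be removed by a diagonal unitary matrix. Let $\pi_n$ be the probability that $\mathbb T_p$, with an extra independent exit edge at its root, is a trap.

\begin{lemma}\label{l:trap}
If $\eps\le1/2-a$, then $\pi_n\ge n^{-2a(1+\kappa)-\delta}$ for every $\delta>0$ and all large $n$.
\end{lemma}

\emph{Proof.} Consider a path $u=v_0,\ v=v_1,\ldots,v_L$ with a bush $B_j$ rooted at each $v_j$, $j\ge1$. Let $w_j>0$ be the weight of $v_{j-1}v_j$, and let $-1/X_j$ be the root Green function of $B_j$ at $E$. We call $(w_j,B_j)$ a \emph{step}. It defines a matrix $A_j$ as in \eqref{Lam}. Tame steps are defined in Section \ref{s:mat}.

Let the steps be independent, with $B_j\sim\mathbb T_{p_*}$. The \emph{weight} of an event concerning $L$ steps is $p_*^L$ times its probability. The expected number of paths from the root of $\mathbb T_p$ that realize the event is its weight divided by $p$. A trap contains at most $K$ such paths. So it suffices to find an event of weight at least $n^{-2a(1+\kappa)-\delta/2}$ on which the steps form a trap.

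\emph{A sufficient condition.} Let $\mathbf x$ be a coordinate vector of $\mathbb R^2$. Define $\phi$ on the path by
$$\big(w_{j+1}\phi(v_{j+1}),\phi(v_j)\big)^T=\Pi_j\mathbf x\quad(0\le j<L),$$
and extend it to each bush so that $(M-E)\phi=0$ at its non-root vertices. Then $(M-E)\phi$ vanishes on $S\setminus\{v_L\}$, and at $v_L$ it equals $-r$, where $r$ is the first coordinate of $\Pi_L\mathbf x$. If $M\psi=\lambda\psi$ on $S$, Green's identity gives
$$w_1\psi(v)\phi(u)-w_1\phi(v)\psi(u)=-r\psi(v_L)+(E-\lambda)\sum_S\phi\psi .$$
The two choices of $\mathbf x$ show that \eqref{trap} holds provided that, for both choices,
\begin{equation}\label{suff}
|r|+\eta\sum_S|\phi|\le n^{-a}.
\end{equation}

\emph{Blocks.} Fix $s\in(\kappa,1/2)$ and a small $\vartheta>0$. There are arbitrarily large $H$ such that for some $\ell$
\begin{equation}\label{block}
p_*^\ell\,\Pb(H\le\|\Pi_\ell\|<2H)\ge H^{-2s}.
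\end{equation}
Indeed, otherwise summation over dyadic $H$ would bound $p_*^\ell\Ex\|\Pi_\ell\|^{2s'}$ uniformly in $\ell$ for $\kappa<s'<s$. This is impossible because $\Lambda(s')>1$.

At the cost of a factor $2$ in \eqref{block}, we may require all $\ell$ steps to be $C$-tame, with $C$ depending on $H$. Put two further steps in front of them, and apply \eqref{conn} with $\mathbf b$ the top right singular vector of $\Pi_\ell$. If $H$ is large, we obtain for each $\mathbf v\neq0$ an event of weight at least $H^{-2s-\vartheta}$. On this event the $\ell+2$ steps are $C$-tame, and their product $\Pi$ satisfies
$$\|\Pi\mathbf v\|\ge H^{1-\vartheta}\|\mathbf v\|,\qquad\|\Pi\|\le H^{1+\vartheta}.$$

Use $m$ such blocks in succession, each time taking for $\mathbf v$ the image of a fixed vector under the previous blocks. Choose the least $m$ with $H^{m(1-\vartheta)}\ge n^{a+\vartheta}$. With weight at least $n^{-2as-O(\vartheta)}$, the total product $\Pi'$ has $\|\Pi'\|\ge n^{a+\vartheta}$, and all partial products have norm at most $n^{a+O(\vartheta)}$.

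\emph{Tuning to the energy $E$.} Append two steps, and apply \eqref{conn} with $\mathbf v$ the top left singular vector of $\Pi'$ and $\mathbf b=(1,0)$. At a constant cost, the rows $\mathbf r_1,\mathbf r_2$ of the new product satisfy $\|\mathbf r_1\|\ge c\|\Pi'\|$ and $\|\mathbf r_2\|\le C\|\Pi'\|$. The determinant is $1$. Hence
$$\mathbf r_2=x\,\mathbf r_1+\mathbf r^\perp,\qquad |x|\le C,\qquad\|\mathbf r^\perp\|=1/\|\mathbf r_1\| .$$
Append a last tame step with $w\in[1,2]$ and $|X-w^2x|\le\|\mathbf r_1\|^{-2}$. By \eqref{dens}, this has weight at least $c\|\mathbf r_1\|^{-2}\ge n^{-2a-O(\vartheta)}$. The first row of $\Pi_L$ is $(X\mathbf r_1-w^2\mathbf r_2)/w$, so its norm is at most $3/\|\mathbf r_1\|$.

All $L=O(\log n)$ steps are $C$-tame. Hence $|S|=O(\log n)$, $|r|\le Cn^{-a-\vartheta}$ and $\sum_S|\phi|\le n^{a+O(\vartheta)}$. Since $\eta\le n^{-1/2-a}$ and $a<1/2$, condition \eqref{suff} holds for small $\vartheta$. The total weight is at least $n^{-2a(1+s)-O(\vartheta)}$. It remains to take $s-\kappa$ and $\vartheta$ small. $\blacksquare$

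\subsection{Every eigenvector is large on many traps}

Put
$$s=\kappa/2,\qquad L=n^{\eps(1+2/s)},\qquad k=\lceil L^3\rceil,\qquad m_n=pn\pi_n .$$
By Lemma \ref{l:trap}, $m_n\ge n^c$. We take $\eps$ so small that $k^6\le\min(m_n,n^{1/5})$. We say that $\psi$ \emph{misses} a trap $S$ if $\max_S|\psi|<k^{-4}n^{a-1/2}$.

Consider first a planted model. Take $k$ independent copies of $\mathbb T_p$ with an exit edge, conditioned to be traps. Given these, let $M_0$ be a copy of $M_N$ on the remaining $N\ge n-kK$ vertices. Attach the traps to independent uniform vertices $u_1,\ldots,u_k$ of $M_0$. Call the resulting configuration \emph{bad} if some unit eigenvector, with eigenvalue in $I_n$ and supported on a component of size at least $\sqrt n$, misses all $k$ traps.

\begin{lemma}\label{l:plant}
The planted configuration is bad with probability $o(1)$.
\end{lemma}

\emph{Proof.} Condition on the traps. Let $\Cg_0$ be the set $\Cg$ for $M_0$. Let $P$ be the spectral projection of $M_0|_{\Cg_0}$ onto $[E-2\eta,E+2\eta]$. We first show that with high probability
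\begin{equation}\label{samp}
\sum_{l=1}^k|\phi(u_l)|^2\ge\frac k{2n}\|\phi\|^2\qquad\text{for all }\phi\in\operatorname{Ran}P .
\end{equation}

We have $P_{jj}\le5\eta\Im(M_0-z)^{-1}_{jj}$. Let $\chi$ be the indicator of $\{j:P_{jj}\le L/n\}$. Theorem \ref{t:mom} for $M_N$ gives
$$\Ex\|P(1-\chi)P\|\le\Ex\sum_j(1-\chi(j))P_{jj}\le(n/L)^s\,Cn\eta^{1+s}=Cn^{-\eps}.$$
Given $M_0$, the matrix $\Gamma=\sum_l\chi(u_l)Pe_{u_l}e_{u_l}^*P$ is a sum of $k$ independent terms of rank at most one and norm at most $L/n$. Its mean is $(k/N)P\chi P$. Its variance in the Hilbert--Schmidt norm is at most $kL^2/n^2=o(k^2/n^2)$. This proves \eqref{samp}.

Next let $\tau_j=(|M_0-z|^{-1})_{jj}$. Summing \eqref{apr} over dyadic scales between $\eta$ and $1$, we get $\Ex\tau_j\le C\log n$. So with high probability
\begin{equation}\label{tau}
\sum_l\tau_{u_l}\le k^2 .
\end{equation}

Assume \eqref{samp} and \eqref{tau}. Suppose that the configuration is bad, and let $\psi$ be an eigenvector as in the definition, with eigenvalue $\lambda$. Its restriction $\psi_0$ to $M_0$ is supported on $\Cg_0$, and $\|\psi_0\|=1-o(1)$. Put $\Theta=k^{-4}n^{-1/2}$. By \eqref{trap},
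$$(M_0-\lambda)\psi_0=-\mathbf b,\qquad\mathbf b=\sum_lb_le_{u_l},\qquad |b_l|\le\Theta,\qquad|\psi_0(u_l)|\le\Theta .$$
Thus $P\psi_0=\psi_0+\mathcal G\mathbf b$, where $\mathcal G=(1-P)(M_0-\lambda)^{-1}$ on $\ell^2(\Cg_0)$.

We have $|\mathcal G|\le3|M_0-z|^{-1}$. Therefore $|\mathcal G_{jl}|\le3\sqrt{\tau_j\tau_l}$ and $\|\mathcal Ge_j\|\le3\sqrt{\tau_j/\eta}$. Together with \eqref{tau}, this gives
$$\|\mathcal G\mathbf b\|\le3k^{3/2}\Theta\sqrt n=o(1),\qquad|(\mathcal G\mathbf b)(u_l)|\le3k^{5/2}\Theta .$$
Hence $\|P\psi_0\|\ge1/2$, while $\sum_l|(P\psi_0)(u_l)|^2\le16k^6\Theta^2=16k^{-2}/n$. This contradicts \eqref{samp}. $\blacksquare$

\medskip
We return to $M$. A trap is determined by its directed exit edge. Call two traps \emph{compatible} if they are disjoint and neither exit edge ends in the other trap. If two traps are incompatible, then the exit edge of one has an endpoint in the other. At most $2K$ directed edges have an endpoint in a given trap. So any family of $m$ traps contains at most $4Km$ incompatible ordered pairs, equal pairs included. In particular, each vertex lies in at most $4K$ traps.

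Let $\mathcal N$ be the number of traps. By (P1) and the last paragraph,
$$\Ex\mathcal N=m_n(1+O(K^2/n)),\qquad\operatorname{Var}\mathcal N\le C(m_n^2K^2/n+Km_n).$$
So $|\mathcal N/m_n-1|\le k^{-2}$ with high probability, and then $\mathcal N^k=(1+o(1))m_n^k$. By (P1) and Lemma \ref{l:plant}, the expected number of bad ordered $k$-tuples of pairwise compatible traps is $o(m_n^k)$. Hence with high probability there are fewer than $\mathcal N^k/4$ of them.

Suppose that a unit eigenvector of the giant component with eigenvalue in $I_n$ misses all but at most $\mathcal N/(2k)$ traps. Then at least $\mathcal N^k/2$ ordered $k$-tuples consist of missed traps. At most $4k^2K\mathcal N^{k-1}=o(\mathcal N^k)$ of these contain an incompatible pair, and the others are bad. This is a contradiction. Therefore, with high probability, every such eigenvector satisfies
$$\#\{j:|\psi(j)|\ge k^{-4}n^{a-1/2}\}\ge\frac{\mathcal N}{8kK}.$$
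Recall that $k=n^{O(\eps)}$. Apply this bound and Lemma \ref{l:trap} with a slightly larger value of $a$, and then take $\eps$ small. This gives the lower bound in (ii) and completes the proof. $\blacksquare$

\section{Proof of Theorem \ref{t:large}}\label{s:large}

Let $m_{sc}(z)$ be the root of $m^2+zm+1=0$ in $\mathbb H$. For $E\in I$ and $0\le\eta\le1$ its values form a compact subset of $\mathbb H$. The other root is $1/m_{sc}$, which stays away from $\Hb$. Choose $\chi\in C_c(\mathbb H)$ with $0\le\chi\le1$ that equals $1$ near this compact set. For $E\in I\setminus\{0\}$ put $u(\eta)=\int\chi\,d\mu_{E+i\eta}$. By uniqueness and \eqref{apr2}, $u$ is continuous on $(0,1]$. In this section the constants do not depend on $p$.

Suppose that $\eta=1$ or $u(\eta)\ge1/2$. Then in \eqref{cav} we have $\Im D\ge c$ outside an event of probability $Ce^{-cp}$. This is obvious in the first case. In the second case it is Chernoff's bound for the terms with $g_j\in\operatorname{supp}\chi$.

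Hence $\Pb(|g|>1/c)\le Ce^{-cp}$, and with probability $1-o(1)$ no term of \eqref{cav} has $|g_j|>1/c$. Here $o(1)$ refers to $p\to\infty$ and is uniform in $E$ and $\eta$. The truncated sum has mean $\bar g=\Ex[g;|g|\le1/c]$ and variance $O(1/p)$. Thus $D=z+\bar g+o(1)$ in probability, $\Im(z+\bar g)\ge c/2$, and
$$\bar g=-\frac1{z+\bar g}+o(1).$$
It follows that $\bar g=m_{sc}(z)+o(1)$, and that $g=m_{sc}(z)+o(1)$ in probability. So $u(\eta)\ge3/4$ if $p\ge p_0(I)$. By continuity, $u\ge3/4$ on all of $(0,1]$. This proves \eqref{deloc}.

For the second assertion fix $E\neq0$ and $s<1/2$. We have $\|A\|\le(1+|X|)/w+w$ and $p_*\le pe^{1-p}$. By \eqref{apr3},
$$\Lambda(s)\le p_*\Ex\|A\|^{2s}\le C_sp^{1+s}e^{-p}.$$
Hence $\kappa>s$ for large $p$. $\blacksquare$

\section{Appendix}

\subsection{Pendant trees}\label{s:pend}

We use the following standard facts about the graph of $M_N$. W.o.p.\ all degrees are at most $K$, exactly one component has more than $K$ vertices, and its size is at least $cn$. See the proof of \cite[Theorem 5.4]{JLR}, with $\log^2n$ as the cutoff for small components.

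Prescribe disjoint labelled trees with $m\le n^{1/4}$ vertices in total, and for each tree an exit edge that ends outside all of them. They are pendant trees of $M_N$ with probability
$$(p/n)^m(1-p/n)^{mN+O(m^2)}=(p/n)^me^{-pm}(1+O(\varrho)),\qquad\varrho=m(m+n-N)/n .$$
Given this event, their weights are independent Gaussians, and the rest of the matrix is an independent copy of $M_{N-m}$. On the other hand, the shape of a finite rooted tree $T$ has probability
$$\Pb(\mathbb T_p=T)=\frac{p^{|T|-1}e^{-p|T|}}{|\operatorname{Aut}T|}=\frac{p_*}p\,\Pb(\mathbb T_{p_*}=T).$$
Summation over the labels gives three consequences.
\begin{enumerate}
\item[(P1)] The expected number of ordered $k$-tuples of pairwise compatible pendant trees with shapes $T_1,\ldots,T_k$, rooted at their exits, is
$$(1+O(\varrho))(pn)^k\prod_l\Pb(\mathbb T_p=T_l).$$
\item[(P2)] The expected number of pendant trees in which the path from vertex $1$ to the exit carries the bushes $B_1,\ldots,B_j$ is
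$$(1+O(\varrho))\,p_*^j\prod_l\Pb(\mathbb T_{p_*}=B_l).$$
\item[(P3)] The probability that vertex $1$ lies in a connected set of at most $K^3$ vertices, which has exactly one outgoing edge and contains a cycle or a loop, is $O(K^9/n)$. To see this, choose a spanning tree, one of at most $K^3$ exit vertices, and one of at most $K^6$ additional edges.
\end{enumerate}
In (P1) and (P2) every choice of the outer endpoints of the exits has the same probability. So these endpoints are independent uniform vertices of the remaining matrix.

\subsection{Products of transfer matrices}\label{s:mat}

For a bush $B$, let $\phi_B$ be the function that equals $1$ at the root and solves $(M-E)\phi_B=0$ at the other vertices. It is almost surely well defined. A step $(w,B)$ is \emph{$C$-tame} if $|B|$, $\|\phi_B\|_1$ and $\|A\|$ are at most $C$. Almost every step is $C$-tame for some $C$.

With positive probability $\mathbb T_{p_*}$ is a path with two edges starting at the root. In that case
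$$X=E-\frac{W'}{E-W''/E},$$
where $W',W''$ are independent copies of $W$. It follows that $\Ex|X|=\infty$. Now restrict to $|E-W''/E|\in[|E|/4,|E|/2]$, which allows both signs, and use that the density of $W'$ is bounded below on bounded intervals. We find that for every $C_1$ there is $c>0$ such that
\begin{equation}\label{dens}
\Pb\big(X\in\Delta,\ \text{the step is $c^{-1}$-tame}\mid w\big)\ge c|\Delta|
\end{equation}
for all intervals $\Delta\subset[-C_1,C_1]$ and all $w\in[1,2]$.

\begin{lemma}\label{l:kappa}
There is $c_0\in(0,1)$ such that for all unit vectors $\mathbf v,\mathbf b\in\mathbb R^2$
\begin{equation}\label{conn}
\Pb\big(|\langle A_2A_1\mathbf v,\mathbf b\rangle|\ge c_0,\ \text{both steps are $c_0^{-1}$-tame}\big)\ge c_0 .
\end{equation}
Moreover, there is $\kappa\in(0,1/2)$ such that $\Lambda<1$ on $[0,\kappa)$, $\Lambda(\kappa)=1$, and $\Lambda>1$ on $(\kappa,1/2)$.
\end{lemma}

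\emph{Proof.} We have $w\langle A\mathbf v,\mathbf b\rangle=b_1(Xv_1-w^2v_2)+b_2v_1$. By \eqref{dens}, the law of $(X,w)$ has an absolutely continuous component. So with positive probability the first coordinate of $A_1\mathbf v$ is nonzero. Given this, $\langle A_2A_1\mathbf v,\mathbf b\rangle\ne0$ with positive probability. Hence \eqref{conn} holds in a neighborhood of each pair $(\mathbf v,\mathbf b)$ with some constant, and compactness makes the constant uniform.

The limit in \eqref{Lam} exists by submultiplicativity, and $\log\Lambda$ is convex by H\"older's inequality. Conditioning on $A_3$ and using \eqref{conn}, we get $\Ex\|A_3A_2A_1\mathbf v\|^{2s}\ge c_0^2\Ex\|A\|^{2s}$ for every unit $\mathbf v$ and $s<1/2$. By iteration,
$$p_*\big(c_0^2\,\Ex\|A\|^{2s}\big)^{1/3}\le\Lambda(s)\le p_*\Ex\|A\|^{2s}.$$
By \eqref{apr3}, the right side is finite for $s<1/2$ and tends to $p_*<1$ as $s\downarrow0$. Since $\Ex|X|=\infty$, the left side tends to infinity as $s\uparrow1/2$. The assertion now follows from convexity. $\blacksquare$

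\subsection{A concentration inequality}

The following argument is in the spirit of \cite{Ch}.

\begin{lemma}\label{l:conc}
Let $F_1,\ldots,F_N$ be real functions of $M$, bounded by a power of $n$, which are permuted accordingly when the vertices are relabelled. Let $Y=N^{-1}\sum_jF_j$ and $b=n^{-c}$. Suppose that
\begin{enumerate}[(a)]
\item $|Y-Y'|\le b$ for some function $Y'$ of $M^{(1)}$;
\item $\Ex[|F_1|\,|\,M^{(1)}]\le C$;
\item $\Ex[F_1\,|\,M^{(1)}]\le b$ w.o.p.
\end{enumerate}
Then $Y\le b^{1/4}$ w.o.p.
\end{lemma}

\emph{Proof.} For fixed even $q\ge2$, symmetry and the three hypotheses give
\begin{align*}
\Ex Y_+^q=\Ex F_1Y_+^{q-1}&\le\Ex F_1(Y'_+)^{q-1}+C_qb\,\Ex|F_1|(Y'_++b)^{q-2}\\
&\le C_qb\,\Ex\big[(Y_++2b)^{q-1}+(Y_++2b)^{q-2}\big]+O(b^q).
\end{align*}
By Young's inequality, $\Ex Y_+^q\le C_qb^{q/2}$. Hence $\Pb(Y>b^{1/4})\le C_qb^{q/4}$, and $q$ is arbitrary. $\blacksquare$

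\end{document}
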